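\documentclass[reqno,11pt]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\Gh}{\mathcal{G}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\nlra}{\nleftrightarrow}
\renewcommand{\Cap}{\operatorname{Cap}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\e}{\varepsilon}

\title{Sharpness for loop percolation in three and higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

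\begin{abstract}
We prove that in subcritical loop percolation on $\Z^d$, $d\ge3$, connections made of loops of diameter at most $r$ decay exponentially on scale $r$. This confirms the conjecture $\alpha_1=\alpha_c$ of Y.~Chang and A.~Sapozhnikov in every dimension. It follows that throughout the subcritical phase the one-arm probability and the two-point function are given, up to constants, by the cost of attaching one large loop to local clusters.
\end{abstract}
\maketitle

\section{Introduction}

Loop percolation concerns the clusters formed by a Poisson ensemble of random walk loops. It goes back to \cite{LJL13} and is tied to the Gaussian free field by the coupling of \cite{Lup16}. For $d\ge3$ and an intensity $\alpha>0$, the model is built in three steps:
\begin{itemize}
\item a loop is a nearest-neighbor path $\omega$ in $\Z^d$ with $\ell(\omega)\ge2$ steps that ends where it starts, and its weight is $\mu(\omega)=\ell(\omega)^{-1}(2d)^{-\ell(\omega)}$;
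\item the loop soup contains, independently for each $\omega$, a Poisson number of copies of $\omega$ with mean $\alpha\mu(\omega)$;
\item two vertices lie in the same cluster if they are joined by a chain of loops of the soup in which consecutive loops share a vertex.
\end{itemize}
Write $\P_\alpha$ for the law of the soup. Infinite clusters appear at a threshold $\alpha_c\in(0,\infty)$, see \cite{LJL13,CS16}. A single loop joins the origin to distance $n$ with probability of order $n^{2-d}$, so connection probabilities never decay exponentially. Sharpness has to mean something else here: that below $\alpha_c$, large loops are the \emph{only} source of long connections.

\textbf{Our contribution}. We prove this in all dimensions $d\ge3$. For every $\alpha<\alpha_c$, uniformly in $r$ and $n$,
\begin{equation}\label{eq:main}
\P_\alpha\big(B_r\lra\partial B_n\text{ using loops of diameter at most }r\big)\le Ce^{-cn/r}.
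\end{equation}
It follows that the crossing probabilities of annuli in the full soup stay away from one. Chang and Sapozhnikov \cite{CS16} introduced the threshold $\alpha_1$ up to which this happens, and conjectured that it equals $\alpha_c$. We also obtain the order of the one-arm probability and of the two-point function for all $\alpha<\alpha_c$, in terms of the expected capacity of the local cluster of the origin.

Let $\alpha_\#$ be the threshold for finite expected cluster size. It is positive for $d\ge5$ and zero for $d=3,4$, see \cite{CS16}. For $d\ge5$ and $\alpha<\alpha_\#$, Vogel \cite{Vog25} proved a one-arm version of \eqref{eq:main}, and used it to compute the one-arm probability and the two-point function to first order. Gao \cite{Gao26} proved \eqref{eq:main} for $d\in\{3,4,5\}$ and $\alpha<1/2$ by a comparison with the metric graph. He also introduced the threshold $\alpha_*$ up to which small loops do not cross annuli, and showed that $1/2\le\alpha_*\le\alpha_c$ in these dimensions.

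Two features of the model stand in the way of the methods developed for Boolean percolation in \cite{DRT20,DT22}. Loops of all sizes occur with a scale-invariant density, so large loops are not an error term. Moreover loops are thin, so a loop that passes close to two clusters need not join them. We therefore measure a cluster by its \emph{mass}, the expected number of independent random walks of a given scale that hit it. The first half of the proof bounds the mass, uniformly in the scale. Its main tool is Lemma~\ref{lem:two}, which says that a loop conditioned to join two arbitrary sets is still typical for every subadditive function. The second half shows that clusters of small mass cannot be long.

Several steps adapt known ideas. We use the differential inequality of Aizenman and Barsky \cite{AB87}, the Simon--Lieb and last-exit arguments in the form given in \cite{DCT16}, and sprinkling as in \cite{GM90,BT17}. The plan of bounding a susceptibility with a cutoff first, and the correlation length afterwards, follows Hutchcroft's work on long-range percolation \cite{Hut22,Hut25}.

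\textbf{Open questions}: we do not prove the second conjecture of \cite{CS16}, restated in \cite{Vog25}, that $\alpha_\#=\alpha_c$ for $d\ge5$. By Theorem~\ref{thm:two} it is equivalent to the finiteness of the expected capacity of the cluster of the origin for all $\alpha<\alpha_c$. For $d=4$, the same theorem turns the question of logarithmic corrections into one about the growth of this capacity. Our arguments use sprinkling and give no information at $\alpha_c$.

We close with some related work. Logarithmic corrections for $d=4$ and small $\alpha$ were obtained in \cite{Vog26}. The supercritical phase was treated in \cite{Cha17}. On the metric graph the threshold is $1/2$ \cite{Lup16,CDL24}, whereas $\alpha_\#>1/2$ on $\Z^d$ for $d\ge5$ \cite{BDKM26}. On regular trees $\alpha_\#=\alpha_c$ \cite{MS26,BDKM26}. For the Brownian loop soup in $\mathbb R^3$, the equality of thresholds conjectured in \cite{JL26} was proved in \cite{Gao26}.

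\section{Results}

Norms and diameters refer to $\ell^\infty$. Let $B_n=\{x\in\Z^d:|x|\le n\}$, with inner boundary $\partial B_n$. The threshold of \cite{CS16} is
\[
\alpha_1=\sup_{\beta>1}\ \inf\Big\{\alpha>0:\limsup_{n\to\infty}\P_\alpha\big(B_n\lra\partial B_{\lceil\beta n\rceil}\big)=1\Big\}.
\]
The threshold $\alpha_*$ of \cite{Gao26} is the supremum of those $\alpha$ for which, for all $0<a<b$, the probability that loops of diameter at most $\rho n$ join $\partial B_{an}$ to $\partial B_{bn}$ tends to zero with $\rho$, uniformly in $n$.

\begin{theorem}\label{thm:one}
Let $d\ge3$ and $\alpha<\alpha_c$. There are $c,C>0$, depending on $d$ and $\alpha$, such that \eqref{eq:main} holds for all $n\ge r\ge1$. Furthermore
\begin{equation}\label{eq:annulus}
\sup_{n\ge1}\P_\alpha(B_n\lra\partial B_{2n})<1 .
\end{equation}
In particular $\alpha_1=\alpha_*=\alpha_c$.
\end{theorem}

\begin{remark}
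The results that \cite{CS16} and \cite{Gao26} prove below $\alpha_1$ or $\alpha_*$ therefore hold in the whole subcritical phase. They include polynomial decay of the one-arm probability and, for $d\le5$, lower bounds on the capacity of a large cluster.
\end{remark}

Let $\Kc_n\ni0$ be the cluster of the origin formed by the loops contained in $B_n$. For a finite set $A$ and $x\in A$, let $e_A(x)$ be the probability that simple random walk from $x$ never returns to $A$, and let $\Cap(A)=\sum_{x\in A}e_A(x)$.

\begin{theorem}\label{thm:two}
Let $d\ge3$ and $0<\alpha<\alpha_c$. For $n\ge1$ and $x\neq0$, with constants depending on $d$ and $\alpha$,
\[
\P_\alpha(0\lra\partial B_n)\asymp\frac{\E_\alpha[\Cap(\Kc_n)]}{n^{d-2}},
\qquad
\P_\alpha(0\lra x)\asymp\P_\alpha\big(0\lra\partial B_{|x|}\big)^2 .
\]
\end{theorem}

\begin{remark}
Up to constants, these are the two formulas of \cite{Vog25}, now in every dimension and for every subcritical intensity. For $d=4$ and small $\alpha$, the first appears in \cite{Vog26}.
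\end{remark}

\section{Proof}

\subsection{Background}

From now on $c,C$ depend only on $d$. A loop is identified with its range when it is used as a set, and copies of a loop count as different loops. A vertex that no loop visits is a cluster by itself. Write $\Cl(A)$ for the union of the clusters meeting $A$, and $A\lra A'$ if $\Cl(A)$ meets $A'$. All soups below are dominated by a subcritical one, so their clusters are finite.

We use the Mecke equation \cite[Chapter 4]{LP18} and the BK inequality \cite{vdB96} for Poisson processes. We also use that, given $\Cl(A)$, the loops avoiding $\Cl(A)$ form a Poisson process with the restricted intensity. Let $Z$ be a bounded function of a soup $\eta$ with intensity $\nu$, and put $D_\omega Z=Z(\eta+\delta_\omega)-Z(\eta)$. The Poincar\'e inequality \cite[Theorem 18.7]{LP18} reads
\begin{equation}\label{eq:poincare}
\Var Z\le\sum_\omega\nu(\omega)\,\E[(D_\omega Z)^2].
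\end{equation}
If $Z$ is monotone and the intensities $\nu_t$ increase smoothly in $t$, then
\begin{equation}\label{eq:russo}
\int_a^b\sum_\omega\nu_t'(\omega)\,\E_t|D_\omega Z|\,dt\le|\E_bZ-\E_aZ| .
\end{equation}
Indeed, by the Mecke equation the left side is the expected sum of the jumps of $Z$ at the arrival times of loops in the monotone coupling.

Let $X$ be simple random walk and $X[0,n]$ its range up to time $n$. Its transition probabilities satisfy the Gaussian bounds (see \cite{HSC93})
\begin{equation}\label{eq:heat}
cn^{-d/2}e^{-C|x-y|^2/n}\le p_n(x,y)\le Cn^{-d/2}e^{-c|x-y|^2/n}\qquad\text{if }n\ge1,\ p_n(x,y)>0 .
\end{equation}
With $G$ the Green function and $e_A=0$ off $A$, the walk from $x$ hits $A$ with probability $Ge_A(x)\le1$, see \cite[Proposition 4.6.4]{LL10}.

We need two cutoffs. Under $\P_\alpha^r$ only the loops with $\ell(\omega)\le r^2$ are kept. Under $\P_{\alpha,r}$ the intensity is $\nu_{\alpha,r}(\omega)=\alpha e^{-\ell(\omega)/r^2}\mu(\omega)$.

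For an integer $r\ge1$, the \emph{probe} $\gamma_y^r$ is the range of a walk started at $y$ and stopped at
\[
T=r^2\wedge\inf\{t:|X_t-y|=r\}.
\]
Note that $\P(T\ge cr^2)\ge1/2$. Probes are independent of each other and of the soup unless stated otherwise. The \emph{cell} with index $x\in\Z^d$ is $rx+\{0,\dots,r-1\}^d$, and $W_x^r$ is a probe started uniformly in this cell. For $\lambda\ge0$ put
\[
u_x^r(A)=\P(W_x^r\text{ meets }A),\qquad
\|A\|_{r,\lambda}=r^{-d}\sum_{y\in\Z^d}e^{\lambda|y|}\,\P(\gamma_y^r\text{ meets }A).
\]
The \emph{mass} of $A$ is $m_r(A)=\|A\|_{r,0}=\sum_xu_x^r(A)$. Let $\Lambda_L=\{0,\dots,L-1\}^d$. A probe contains the probes of smaller scale made from the same walk, so
\begin{equation}\label{eq:scales}
u_x^{Lr}(A)\ge L^{-d}\sum_{y\in Lx+\Lambda_L}u_y^r(A),\qquad m_r(A)\le L^dm_{Lr}(A).
\end{equation}

\subsection{Results for the loop measure}

A function $F$ on finite subsets of $\Z^d$ is called \emph{subadditive} if $0\le F(A)\le F(A\cup A')\le F(A)+F(A')$.

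\begin{lemma}\label{lem:walk}
Let $F$ be subadditive and $\bar F>0$.
\begin{enumerate}
\item[(a)] If $\E F(\gamma_y^r)\le\bar F$ for all $y$, then $\E_y\exp\big(cF(X[0,n])/\bar F\big)\le e^{C(1+n/r^2)}$. In particular $\E[F(\gamma_y^r)^2]\le C\bar F^2$.
\item[(b)] If $\E F(\gamma_y^r)\le\bar Fe^{\lambda|y|}$ for all $y$, and $r^2\le n\le\lambda^{-2}$, then $\E_yF(X[0,n])\le C(n/r^2)\bar Fe^{\lambda|y|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Cut the walk into rounds. A round runs a probe, but ends early if the value of $F$ on its range reaches $4\bar F$. Since $F(\{y\})\le\bar F$, each round contributes at most $5\bar F$. Given the past, it lasts at least $cr^2$ steps with probability at least $1/4$. The number $N$ of rounds started by time $n$ thus satisfies $\E e^{cN}\le e^{C(1+n/r^2)}$.

(b) Use complete probes as rounds. The same bound on $N$ holds, and the expectation is at most $\bar F\,\E_y[N\max_{t\le n}e^{\lambda|X_t|}]$. Apply Cauchy--Schwarz.
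\end{proof}

\begin{lemma}\label{lem:pairs}
There is $C_0$ with the following property. A soup with intensity $\delta\mu$ on $\{\ell\le C_0r^2\}$ can be coupled with a Poisson process of pairs of independent probes $(W_x^r,W_y^r)$, of rate $c\delta$ for each $x,y$ with $|x-y|\le1$, so that each pair lies in a single loop.
\end{lemma}

\begin{proof}
Take $C_0$ to be a large multiple of $4$ and consider loops of even length $n\in[C_0r^2/2,C_0r^2]$. Mark each with a uniform $t\in\{C_0r^2/4,\,C_0r^2/4+1\}$ and extract the probes starting at times $0$ and $t$. Fix two possible probe paths whose starting points are within distance $2r$. For the value of $t$ with the right parity, each of the two remaining arcs has total weight at least $cr^{-d}$, by \eqref{eq:heat}. Summing over $n$ with weight $1/n$, the intensity of this pair of paths is at least $c\delta r^{-2d}$ times the product of their probabilities. Thin the process.
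\end{proof}

Raising $\alpha$ by $\delta$ therefore supplies an independent process of pairs on scale $r$. This holds under $\P_{\alpha,R}$ if $R\ge r$, and under $\P_\alpha^R$ if $R^2\ge C_0r^2$. The pairs join given sets $A,A'$ with probability at least
\begin{equation}\label{eq:glue}
1-\exp\Big(-c\delta\sum_xu_x^r(A)u_x^r(A')\Big).
\end{equation}

The next lemma concerns loops that meet one set. Put $b_q=q$ if $d\ge4$ and $b_q=2^q$ if $d=3$.

\begin{lemma}\label{lem:one}
Let $r=2^qs$ with $q\ge1$, and let $\lambda\le1/r$. If $F$ is subadditive and $\E F(\gamma_y^s)\le\bar Fe^{\lambda|y|}$ for all $y$, then for finite $A$
\[
\sum_{\omega\text{ meets }A,\ s^2<\ell(\omega)\le r^2}\mu(\omega)F(\omega)\le Cb_q\bar F\,\|A\|_{s,\lambda}.
\]
\end{lemma}

\begin{proof}
Let $\tau$ be the entrance time of $A$. We claim that loops of length $n$ contribute at most
\begin{equation}\label{eq:oneset}
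Cn^{-1-d/2}\sum_x\E_x\big[\one\{\tau\le n\}\,\E_{X_\tau}F(X[0,n])\big].
\end{equation}
For $n<24$, re-root the loop at a visit to $A$. Let $n\ge24$. Since $\mu$ is invariant under cyclic shifts, we may keep only the loops that visit $A$ during $[0,n/4]$, at the cost of a factor $4$. Let $\tau'$ be the last such visit and $n'=\lfloor2n/3\rfloor$. The cyclic arcs $[\tau,\tau+n']$ and $[\tau'-n',\tau']$ cover the loop, and they contribute equally by time reversal. At least $n/12$ steps remain after the first arc, so the loop closes with probability at most $Cn^{-d/2}$. This proves the claim.

By Lemma~\ref{lem:walk}(b), the inner expectation in \eqref{eq:oneset} is at most $C(n/s^2)\bar Fe^{\lambda|X_\tau|}$. The function $B\mapsto\sum_x\max_{y\in(x+B)\cap A}e^{\lambda|y|}$ is subadditive and translation invariant, and its mean on a probe is at most $es^d\|A\|_{s,\lambda}$. The same lemma gives $\sum_x\E_x[e^{\lambda|X_\tau|};\tau\le n]\le C(n/s^2)s^d\|A\|_{s,\lambda}$. Finally, $s^{d-4}\sum_{s^2<n\le r^2}n^{1-d/2}\le Cb_q$.
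\end{proof}

The following estimate for loops that meet two sets is uniform in the sets.

\begin{lemma}\label{lem:two}
Let $\nu=\nu_{\alpha,R}$ with $r\le R\le2r$, and let $w(\omega)=1+\ell(\omega)/r^2$. Let $F$ be subadditive with $\E F(\gamma_y^r)\le\bar F$ for all $y$. For disjoint sets $A,A'$ with $A$ finite, and for $j\ge1$,
\[
\sum_{\omega\text{ meets }A\text{ and }A'}\nu(\omega)w(\omega)\Big(\frac{F(\omega)}{w(\omega)}\Big)^j
\le C_j\bar F^j\sum_{\omega\text{ meets }A\text{ and }A'}\nu(\omega)w(\omega).
\]
\end{lemma}

\begin{proof}
Consider first a bridge of $n\ge1$ steps from $x$ to $y$. By \eqref{eq:heat}, each of its two halves, read from its end of the bridge, has density at most $Ce^{C|x-y|^2/n}$ with respect to a free walk. By Lemma~\ref{lem:walk}(a),
\begin{equation}\label{eq:bridge}
\E[F(\text{bridge})^j]\le C_j\bar F^j\big(1+n/r^2+|x-y|^2/n\big)^j .
\end{equation}

Let $\sigma_1,\sigma_2$ be the first and last times at which $\omega$ visits $A$, and define $\sigma_1',\sigma_2'$ in the same way for $A'$. The intervals
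\[
[\sigma_1\vee\sigma_1',\ell(\omega)],\qquad[0,\sigma_2\wedge\sigma_2'],\qquad[\sigma_1,\sigma_2'],\qquad[\sigma_1',\sigma_2]
\]
cover $[0,\ell(\omega)]$, where an interval with reversed endpoints is dropped. It is enough to prove the lemma with $F$ evaluated on one of the four arcs. Each arc has the following property. If it is replaced by any path with the same endpoints, the new loop still meets $A$ and $A'$, and the inserted path is its arc of the same type.

Fix the part of the loop outside the arc. Say that it has $n_0$ steps and that the arc runs from $x$ to $y$. Under the measure $\nu w$, the length $n$ of the arc has weight proportional to $b(n)p_n(x,y)$, where
\[
b(n)=e^{-(n_0+n)/R^2}\Big(\frac1{n_0+n}+\frac1{r^2}\Big),
\]
and given $n$ the arc is a bridge. If $n=0$ then $F\le\bar F$. Since $w\ge1+n/r^2$, by \eqref{eq:bridge} it remains to bound the $j$-th moment of $|x-y|^2/(nw)$.

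Let $J$ be a large odd constant. Then $p_n(x,y)\le Ce^{-c|x-y|^2/n}p_{Jn}(x,y)$ by \eqref{eq:heat}, and $b(n)\le Je^{Jw}b(Jn)$. Hence, whenever $|x-y|^2/(nw)$ exceeds a large constant,
\[
b(n)p_n(x,y)\big(|x-y|^2/n\big)^j\le C_j\,b(Jn)p_{Jn}(x,y).
\]
Summing over these $n$ completes the proof.
\end{proof}

\subsection{The mass of a subcritical cluster}

This section proves the following bound.

\begin{proposition}\label{prop:mass}
If $\alpha<\alpha_c$, then $\sup_r\E_\alpha^r\big[m_r(\Cl(\gamma_0^r))^2\big]<\infty$.
\end{proposition}

Fix a scale $r$, which we often omit from the notation. A \emph{ghost process} $\Gh$ of rate $h$ on $V\subset\Z^d$ consists of a Poisson($h$) number of copies of $W_x$ for each $x\in V$. Ghosts are targets and do not merge clusters. For $V=\Z^d$ put
\[
M_{\alpha,r}(h)=\P_{\alpha,r}(\gamma_0^r\lra\Gh)=\E_{\alpha,r}\big[1-e^{-hm_r(\Cl(\gamma_0^r))}\big],\qquad M_\alpha(h)=\sup_rM_{\alpha,r}(h).
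\]
We first show that $M_\alpha(h)\to0$ as $h\to0$, by means of a finite-size criterion for percolation. A differential inequality then gives Proposition~\ref{prop:mass}.

For $\delta\in(0,1]$ and $t\in[0,1]$ let $\nu_t=\nu_{\alpha+\delta t,(1+t)r}$. Then $\nu_t'\ge c\delta w\nu_t$, with $w$ as in Lemma~\ref{lem:two}. A loop $\omega$ is \emph{pivotal} for a probe $S$ if $S\nlra\Gh$ and $\omega$ meets both $\Cl(S)$ and $\Cl(\Gh)$. Let $\pi_t(\omega)$ be the probability of this event. By \eqref{eq:russo},
\begin{equation}\label{eq:pivotal}
\int_0^1\sum_\omega w(\omega)\nu_t(\omega)\pi_t(\omega)\,dt\le\frac C\delta\,\P_{t=1}(S\lra\Gh).
\end{equation}
After conditioning on $\Cl(S)$ and $\Cl(\Gh)$, Lemma~\ref{lem:two} applies to the measure $\nu_t\pi_t$.

Set $\e=1/100$. For integers $k,L\ge1$ define the functions of the soup
\[
v_x=\P(W_x\lra\Gh\mid\eta),\qquad Y=\sum_{x\in\Lambda_L}(1-v_x)^k .
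\]
The next lemma is a sharp threshold result for $Y$. Probes and ghosts stay on scale $r$ in its conclusion.

\begin{lemma}\label{lem:boost}
There is $c_0>0$ such that the following holds for large $L$, uniformly in $r,k\ge1$, $y\ge0$, $h\in(0,1]$, $\delta\in[L^{-\e},1]$ and $V\in\{\Lambda_L,\Z^d\}$. Suppose that $\P_{\alpha,r}(Y\le y)\ge L^{-\e}$. Double the ghost rate and, if $V=\Lambda_L$, replace $V$ by a suitable box of side at most $3L$. Then
\[
\P_{\alpha+\delta,2r}\Big(Y\le y+kL^{10\e}/h\quad\text{or}\quad\min_{x\in\Lambda_L}v_x\ge c_0\Big)\ge1-L^{-10d}.
\]
\end{lemma}

\begin{proof}
Use $\nu_t$ with $\delta/2$ in place of $\delta$. A \emph{connection} from $A$ is a possibly empty sequence of loops followed by a ghost, in which the first member meets $A$ and consecutive members meet. Let $N(A)$ be the largest number of connections from $A$ no two of which share a member. The function $F(A)=\E_{t=1}N(A)$ is subadditive, and $\bar F=\sup_z\E F(\gamma_z)$ is finite.

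\textbf{Case 1:} $\bar F>L^{2\e}$. Choose $z$ with $\E F(\gamma_z)\ge\bar F/2$. By Lemma~\ref{lem:walk}(a) and the Paley--Zygmund inequality, $\P(F(\gamma_z)\ge\bar F/4)\ge2c_0$. Replace the region in which ghosts start by the union of its translates by $z'-z$, with $z'$ ranging over the cells of $\Lambda_L$. If $V=\Lambda_L$, this fits in a box of at most $3L$ cells per side. For the new $F$, and the old $\bar F$, we have $\P(F(W_x)\ge\bar F/4)\ge2c_0$ for all $x\in\Lambda_L$.

Now multiply the intensities of loops and ghosts by $e^\theta$, and let $f(\theta)=\P(A\nlra\Gh)$. Condition on $\Cl(A)$ and on $A\nlra\Gh$. Resampling the loops and ghosts that meet $\Cl(A)$ produces an unconditioned configuration. In each of its connections from $A$, the last member that meets $\Cl(A)$ would join $A$ to $\Gh$ if it were added to the original configuration. The conditional expectation of the total intensity of such objects is therefore at least $F(A)$. By \eqref{eq:russo}, $f(a)-f(b)\ge F(A)\int_a^bf$, and so $f(\theta)\le e^{-\theta F(A)}$. Take $\theta=c\delta$. Markov's inequality gives $\P(v_x<c_0)\le C\exp(-cL^\e)$ for each $x\in\Lambda_L$, which suffices.

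\textbf{Case 2:} $\bar F\le L^{2\e}$. We first show that one loop rarely has a large effect. Put $B=L^{4\e}$, and let $H(\omega)$ be the total intensity of ghosts that meet $\Cl(\omega)\setminus\Cl(\Gh)$. If $\omega$ is pivotal for $W_x$, then $W_x$ meets this set. Hence
\begin{equation}\label{eq:jump}
\sum_{x\in\Lambda_L}D_\omega v_x\le\frac{2Bw(\omega)}h+R(\omega),
\end{equation}
where $R(\omega)=\sum_{x\in\Lambda_L}\P\big(\omega\text{ is pivotal for }W_x,\ H(\omega)>2Bw(\omega)\mid\eta\big)$. We claim that
\begin{equation}\label{eq:error}
\int_0^1\sum_\omega\nu_t(\omega)\,\E_tR(\omega)\,dt=O(L^{-j})\qquad\text{for every }j .
\end{equation}
Fix $x$ and take $S=W_x$. By \eqref{eq:pivotal}, Lemma~\ref{lem:two} and Markov's inequality, loops with $F(\omega)>L^{3\e}w(\omega)$ contribute $O(L^{-j})$. Assume from now on that $F(\omega)\le L^{3\e}w(\omega)$. Let $a$ be the intensity of ghosts meeting $\Cl(S)$. Then $H\le a+H'$, where $H'$ counts only the ghosts that avoid $\Cl(S)$.

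Given $\eta$ and $S$, a loop meeting $\Cl(S)$ is pivotal with probability $e^{-a}(1-e^{-a'})$, where $a'$ is the intensity of ghosts meeting $\Cl(\omega)$ but not $\Cl(S)$. On $\{a>B\}$ this is at most $2e^{-B/2}$ times its value for the ghost rate $h/2$. By \eqref{eq:pivotal} for that rate, the event $\{a>B\}$ contributes $O(L^{-j})$.

It remains to treat $\{H'>Bw\}$. Condition on $\Cl(S)$ and on $S\nlra\Gh$, and let $N'$ be the value of $N(\omega)$ for the Poisson process of loops and ghosts avoiding $\Cl(S)$. For $b\ge1$,
\begin{equation}\label{eq:search}
\P(H'>b)\le\P(N'\ge b/2)+2e^{-b/8}\,\P(N'\ge1).
\end{equation}
To see this, fix the loops and go through the remaining clusters that meet $\omega$, one at a time. For each, search the unexplored part of the space of ghosts meeting it, at unit speed in intensity, until a ghost is found or that part is exhausted. Ghosts are found at the times of a Poisson process of rate one. They give disjoint connections, because they are reached through different clusters. The search is never cut short at a cluster without ghosts, so it lasts at least $H'$. Thus $\{H'>b,\,N'<b/2\}$ has probability at most $e^{-b/8}$ given the loops. It is impossible unless $N'\ge1$ has probability at least $1-e^{-1}$ given the loops. This proves \eqref{eq:search}.

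By Markov's inequality $\P(N'\ge2L^{3\e}w)\le1/2$, so the BK inequality gives
\[
\P(N'\ge Bw/2)\le e^{-cL^\e}\,\P(N'\ge1).
\]
A loop meeting $\Cl(S)$ is pivotal exactly when $N'\ge1$. Now \eqref{eq:error} follows from \eqref{eq:search} and \eqref{eq:pivotal}.

Put $y_1=kL^{7\e}/h$ and $Z_i=(Y-y-iy_1)_+$. Since $\P_t(Z_i=0)\ge L^{-\e}$,
\[
\Var_tZ_i\ge L^{-\e}\,\E_tZ_i^2\ge L^{-\e}y_1\,\E_tZ_{i+1}.
\]
By \eqref{eq:jump}, $(D_\omega Z_i)^2\le(2kB/h)\,w|D_\omega Z_i|+kL^dR$. Insert both bounds into \eqref{eq:poincare}, integrate over $t\in[i/n,(i+1)/n]$, and use \eqref{eq:russo} and \eqref{eq:error}. For fixed $n$ this gives
\[
\E_{(i+1)/n}Z_{i+1}\le CnL^{-\e}\,\E_{i/n}Z_i+O(L^{-j}).
\]
If $n$ and $j$ are large constants, then $\E_{t=1}Z_n\le L^{-10d}$ for large $L$. So $Y\le y+(n+1)y_1$ with the required probability. Raising the intensities further only decreases $Y$.
\end{proof}

The next lemma merges many sets at once. Let $\Lambda$ be a box and let $A_1,\dots,A_N$ be finite sets. For $x\in\Lambda$ let $S_x$ be the union of $k$ copies of $W_x$. The \emph{label} of $x$ is the least $i$ such that $S_x$ meets $A_i$, if there is one. Add the pairs of Lemma~\ref{lem:pairs}, and let $\sim$ be the equivalence relation generated by $i\sim i'$ whenever some pair meets both $A_i$ and $A_{i'}$. An edge of $\Lambda$ is \emph{bad} unless its two ends have equivalent labels.

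\begin{lemma}\label{lem:merge}
Let $b>0$ satisfy $N\le c\delta b/k^2$. With probability at least $1-e^{-c\delta b/k^2}$, the expected number of bad edges given the pairs is at most
\[
b+2d\sum_{x\in\Lambda}\big(1-u_x(A_1\cup\dots\cup A_N)\big)^k .
\]
\end{lemma}

\begin{proof}
The second term accounts for edges with an unlabeled end. Let the pairs arrive during a unit time interval. If $x$ and $y$ have inequivalent labels, then one of the $k^2$ pairs of probes taken from $S_x$ and $S_y$ meets inequivalent sets. So as long as the expected number of such edges exceeds $b$, classes merge at rate at least $c\delta b/k^2$. There are at most $N$ mergers, and the claim follows from the lower tail of the Poisson law.
\end{proof}

Let $E(L,r)$ be the event that some cluster $A$ has $u_x^r(A)\ge L^{-\e}$ for all $x\in\Lambda_L$.

\begin{lemma}\label{lem:criterion}
For every $\delta_0>0$ the following holds for large $L$ and all $r$. If $\P_{\alpha,r}(E(L,r))\ge1/2$, then $\alpha+\delta_0\ge\alpha_c$.
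\end{lemma}

\begin{proof}
Suppose that $\alpha+\delta_0<\alpha_c$. Take $\delta=L^{-\e}$, $k=\lceil L^{2\e}\rceil$, $h=L^{-3/2}$ and $V=\Lambda_L$. On $E(L,r)$ we have $v_x\ge L^{-\e}/2$ for all $x\in\Lambda_L$, and so $Y\le1$. Both alternatives in Lemma~\ref{lem:boost} give $Y\le L^{7/4}$.

Use $k^2$ independent copies of the new ghost process, in $k$ groups of $k$. For the union $\Gh$ of one group, the sum $\sum_x(1-u_x(\Cl(\Gh)))^k$ has mean at most $Y$ given the soup. For the union of all groups it is therefore at most $2Y$, except with probability $2^{-k}$. The number of ghosts is at most $L^{d-1.4}$, except with superpolynomially small probability. By Lemma~\ref{lem:pairs}, after raising the intensity by $\delta$ we may assume that each ghost lies in a loop. The sets $A_i=\Cl(g_i)$, with $g_i$ ranging over the ghosts, then each lie in a single cluster.

Raise the intensity by $\delta$ again and apply Lemma~\ref{lem:merge} with $b=L^{d-1.1}$. Since $d\ge3$, the expected number of bad edges is at most $2L^{d-1.1}$. Join two uniform points of $\Lambda_L$ by changing one coordinate at a time. This path uses a given edge with probability at most $CL^{1-d}$, so the two points have equivalent labels with probability $1-O(L^{-0.1})$. Hence a single class carries the label of a uniform point with probability $1-O(L^{-0.1})$. We conclude that, with $\P_{\alpha+3\delta,2r}$-probability at least $1-2L^{-10d}$, some cluster $A$ has $u_x^r(A)\ge1/(2k)$ for nine tenths of the $x\in\Lambda_L$.

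By a union bound, with high probability there is such a cluster for every translate $z+\Lambda_L$, $z\in\Lambda_{L^4}$. The clusters of two neighboring translates both have $u_x^r\ge1/(2k)$ on at least $L^d/2$ common cells. By \eqref{eq:glue}, one more increase by $\delta$ joins all of them. In view of \eqref{eq:scales}, the following increasing event has $\P_{\alpha+4\delta,Lr}$-probability at least $1-1/L$:
\begin{equation}\label{eq:step}
\text{some cluster }A\text{ realizes }E(L^3,Lr)\text{ and has }u_x^r(A)\ge1/L\text{ for half of the }x\in\Lambda_L .
\end{equation}

We can now iterate, with $L_{i+1}=L_i^3$ and $r_{i+1}=L_ir_i$. The total increase of the intensity is $4\sum_iL_i^{-\e}\le\delta_0/2$. By Borel--Cantelli, under $\P_{\alpha+\delta_0/2}$ the event \eqref{eq:step} holds for $(L_i,r_i)$ for all large $i$, with clusters $A^{(i)}$. By \eqref{eq:glue} on scale $r_{i+1}$, an independent soup of intensity $\delta_0/2$ fails to join $A^{(i)}$ and $A^{(i+1)}$ with probability at most $\exp(-c\delta_0L_{i+1}^{d-2})$. This is summable, so there is an infinite cluster at intensity $\alpha+\delta_0$, a contradiction.
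\end{proof}

\begin{lemma}\label{lem:tight}
If $\alpha<\alpha_c$, then $M_\alpha(h)\to0$ as $h\to0$.
\end{lemma}

\begin{proof}
Suppose that $M_\alpha(h)>\theta>0$ for all $h$, and fix $\delta\le1$ with $\alpha+4\delta<\alpha_c$. For a large $L$ put $\zeta=L^{-d-1}$, $k=\lceil\log^2L\rceil$ and $n=\lceil\zeta^{-2}\rceil$. Let $L_1=L$ and $L_{j+1}=\zeta^{-3}L_j^d$. Choose $r$ with $M_{\alpha,r}(1/L_{n+1})\ge\theta$, and take $V=\Z^d$.

For ghost rate $1/L_j$, $j\le n$, the average of $v_x$ over $\Lambda_{L_j}$ is at least $\theta/2$ with $\P_{\alpha,r}$-probability at least $\theta/2$. Apply Lemma~\ref{lem:boost} to this box, with exponent $1$ in the definition of $Y$. Under $\P_{\alpha+\delta,2r}$ and for ghost rate $2/L_j$, the average is at least $\theta'=\min(\theta/4,c_0)$ with probability at least $1-\zeta$.

For some $j\le n$, lowering the rate from $2/L_j$ to $2/L_{j+1}$ lowers $\E_{\alpha+\delta,2r}v_0$ by at most $1/n\le\zeta^2$. At the lower rate the average is still at least $\theta'/2$ with probability $1-2\zeta$. Put $R=L_jr$. Let $\Gh$ be the union of $k$ ghost processes with the lower rate, and let $S_x$ be the union of $k$ copies of $W_x^R$. By \eqref{eq:scales},
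\[
\P(S_x\nlra\Gh)\le2\zeta+(1-\theta'/2)^k\le3\zeta .
\]
The mean number of ghosts per cell of scale $R$ is $2k\zeta^3\le\zeta^2$.

The displayed probability stays below $4\zeta$ if we keep only the ghosts within some fixed large distance of the cell $x$. Let $\Lambda$ be a box of cells of scale $R$ that is much larger than this distance, and keep the ghosts within this distance of it. With probability tending to one as $\Lambda$ grows, there are at most $2\zeta^2|\Lambda|$ of them. Place them in loops as in the previous proof, and apply Lemma~\ref{lem:merge} on scale $R$ with $b=\zeta|\Lambda|$. The expected number of bad edges is then at most $C\zeta|\Lambda|$. So some translate of $\Lambda_L$ in $\Lambda$ contains a bad edge with probability at most $C/L$.

Condition on everything except the $S_x$. With probability at least $1/2$, all labels in this translate are equivalent with conditional probability at least $0.9$. The labels are conditionally independent, so there is then one class that contains each label with probability at least $0.8$. Its cluster has $u_x^R\ge0.8/k\ge L^{-\e}$ throughout the translate. Hence $\P_{\alpha+3\delta,R}(E(L,R))\ge1/2$, which contradicts Lemma~\ref{lem:criterion}.
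\end{proof}

\textbf{Proof of Proposition~\ref{prop:mass}}. Fix $\delta\le1$ with $\alpha+\delta<\alpha_c$. Take $V=\Z^d$ and $S=\gamma_0^r$, and write $M=M(t,h)=\P_t(S\lra\Gh)$. The function $F(A)=\P_t(A\lra\Gh)$ is subadditive and has mean $M$ on every probe.

The probability that at least two ghosts meet $\Cl(S)$ is $M-h\partial_hM$. On this event apply Menger's theorem to the intersection graph of $S$, the loops and the ghosts. Either there are two disjoint connections from $S$, or some loop lies on all connections. In the second case let $\omega$ be the last such loop. After its removal $\omega$ is pivotal, and there are two disjoint connections from $\omega$ that avoid $\Cl(S)$. Use the Mecke equation, condition on $\Cl(S)$, and apply the BK inequality. Together with Lemmas~\ref{lem:walk}(a) and~\ref{lem:two}, this gives
\[
M-h\partial_hM\le\E[F(S)^2]+\sum_\omega\nu_t(\omega)\pi_t(\omega)F(\omega)\le CM\Big(M+\sum_\omega w(\omega)\nu_t(\omega)\pi_t(\omega)\Big).
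\]
By \eqref{eq:pivotal} and \eqref{eq:scales},
\begin{equation}\label{eq:AB}
\int_0^1\frac{M-h\partial_hM}{M}\,dt\le\frac C\delta M(1,h)\le\frac C\delta M_{\alpha+\delta}(2^dh).
\end{equation}
The integrand equals $-h\partial_h\log(M/h)$. Divide by $h$, integrate from $h$ to $h_0$, and use $M(t,h)\ge M(0,h)$ and $M(t,h_0)\le1$. Taking the supremum over $r$ gives
\[
\log\frac{h_0M_\alpha(h)}{h}\le\frac C\delta\int_h^{h_0}M_{\alpha+\delta}(2^dh')\,\frac{dh'}{h'} .
\]
By Lemma~\ref{lem:tight}, the right side is at most $\frac12\log(h_0/h)$ if $h_0$ is small. Thus $M_\alpha(h)=O(\sqrt h)$ for every $\alpha<\alpha_c$. The right side is therefore bounded as $h\to0$, and so $M_\alpha(h)=O(h)$ for every $\alpha<\alpha_c$.

Since $M-h\partial_hM$ increases in $t$, \eqref{eq:AB} now bounds its value at $t=0$ by $O(h^2)$, uniformly in $r$. Divide by $h^2$ and let $h\to0$. Fatou's lemma gives $\sup_r\E_{\alpha,r}[m_r(\Cl(\gamma_0^r))^2]<\infty$. Finally, $\P_\alpha^r$ is dominated by $\P_{\alpha',Lr}$ with $\alpha'=\alpha e^{1/L^2}$, and $\alpha'<\alpha_c$ for a large fixed $L$. Apply \eqref{eq:scales}. \qed

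\subsection{Proof of Theorem~\ref{thm:one}}

Fix $\alpha$ and $\delta\le1$ with $\alpha+2\delta<\alpha_c$. We raise the cutoff in steps of a factor $2^q$, where $q$ is large and $4^q\ge C_0$. Constants $K,K'$ may depend on $d,\alpha,\delta$, and constants $K_q$ may also depend on $q$. Let $K_1\ge1$ bound the supremum in Proposition~\ref{prop:mass} at intensity $\alpha+2\delta$. By \eqref{eq:scales},
\begin{equation}\label{eq:second}
\E_{\alpha+2\delta}^{r}\big[m_s(\Cl(\gamma_0^s))^2\big]\le4^{dq}K_1\qquad\text{for }r=2^qs .
\end{equation}
Call $\xi$ \emph{admissible} for $r$ if $\E_\alpha^r\|\Cl(\gamma_0^r)\|_{r,1/\xi}\le2K_1$. There are no loops under $\P_\alpha^1$, so after enlarging $K_1$ the value $1$ is admissible for $r=1$. We want admissible values of order $r$.

The strategy is as follows. A step in which $\xi$ grows fast produces mass at distance about $\xi$. Many such steps spread the mass so thinly that any two given probes are rarely connected. In that situation sprinkling squares the mass, and \eqref{eq:second} then forbids a further fast step. We begin with a Simon--Lieb inequality.

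\begin{lemma}\label{lem:SL}
There are $c_1>0$ and $K\ge16$, not depending on $q$, such that the following holds. Let $r=2^qs$, let $\xi\ge r$ be admissible for $s$, and put $D=Kq\xi$. If $j\ge1$ satisfies
\begin{equation}\label{eq:gap}
\E_\alpha^r\,m_s\big(\Cl(\gamma_0^s)\cap\{jD\le|y|<(j+1)D\}\big)\le c_1/b_q,
\end{equation}
then $Kq(j+1)D$ is admissible for $r$.
\end{lemma}

\begin{proof}
Work under $\P_\alpha^r$. Call a loop \emph{short} if $\ell(\omega)\le s^2$ and \emph{long} otherwise. Put
\[
I=\{|y|<jD\},\qquad O=\{|y|\ge(j+1)D\},\qquad\lambda=\frac1{(j+1)D},\qquad\theta=\frac1\xi .
\]
Grow a set from $\gamma_0^s$ by repeatedly adding the short loops that meet it, and the long loops that meet it inside $I$. Call the result $\Cl^*$.

A point of $\Cl^*$ is reached either by short loops alone, or by short loops after a last long loop. In the second case that loop meets $\Cl(\gamma_0^s)\cap I$, and the two parts of the chain are disjoint. Apply the Mecke equation and the BK inequality for each probe in the definition of the norm. Then apply Lemma~\ref{lem:one} to the function $A\mapsto\E_\alpha^s\|\Cl(A)\|_{s,\theta}$. This gives
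\[
\E\|\Cl^*\|_{s,\theta}\le2K_1\big(1+Cb_q\,\E\|\Cl(\gamma_0^s)\cap I\|_{s,\theta}\big)\le(K')^qe^{\theta jD},
\]
by \eqref{eq:second}. For $A\subset O$ we have $\|A\|_{s,\lambda}\le e^{2-\theta(j+1)D}\|A\|_{s,\theta}$. As $\theta D=Kq$, it follows that $\E\|\Cl^*\cap O\|_{s,\lambda}\le c_1/b_q$ if $K$ is large. For $A$ disjoint from $O$ we have $\|A\|_{s,\lambda}\le e^2m_s(A)$. Hence
\[
\E\|\Cl^*\setminus I\|_{s,\lambda}\le9c_1/b_q,\qquad\E\|\Cl^*\|_{s,\lambda}\le(K')^q .
\]

Given $\Cl^*$, the loops not added are dominated by an independent soup. A point of $\Cl(\gamma_0^s)\setminus\Cl^*$ is joined by such loops to a long one among them that meets $\Cl^*\setminus I$. Put $\Phi=\E\|\Cl(\gamma_0^s)\|_{s,\lambda}$. Lemma~\ref{lem:one} gives
\[
\Phi\le\E\|\Cl^*\|_{s,\lambda}+Cb_q\,\Phi\,\E\|\Cl^*\setminus I\|_{s,\lambda}\le(K')^q+\Phi/2,
\]
if $c_1$ is small. The same holds when the weight $e^{\lambda|y|}$ in $\Phi$ is truncated at any level, which makes $\Phi$ finite. Hence $\Phi\le2(K')^q$.

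Applying Lemma~\ref{lem:walk}(b) to the probe at the origin and to the probes in the norm gives $\E\|\Cl(\gamma_0^r)\|_{r,\lambda}\le(K')^q$, with a larger $K'$. By H\"older's inequality the expectation with $\lambda/p$ in place of $\lambda$ is at most $K_1^{1-1/p}(K')^{q/p}$. For $p=Kq$ and large $K$ this is at most $2K_1$.
\end{proof}

The next lemma is a lower bound. It joins two \emph{independent} clusters, at the price of sprinkling.

\begin{lemma}\label{lem:restart}
Let $\alpha\le\beta<\beta'\le\alpha+2\delta$ and $R^2\ge C_0s^2$. Let $\Cl$ and $\Cl'$ refer to independent soups with law $\P_\beta^R$. For finite sets $A,A'$,
\[
\P_{\beta'}^R(A\lra A')\ge c(\beta'-\beta)^2\,\E\Big[1\wedge\sum_xu_x^s(\Cl(A))\,u_x^s(\Cl'(A'))\Big].
\]
\end{lemma}

\begin{proof}
Write the soup as $\eta\cup\eta_1\cup\eta_2$, with intensities $\beta$, $(\beta'-\beta)/2$ and $(\beta'-\beta)/2$. Let $\Cl(A)$ be the cluster in $\eta$. Obtain $\eta'$ from $\eta$ by resampling the loops that meet $\Cl(A)$, so that $\eta'$ is independent of $\Cl(A)$. We may arrange that each resampled loop belongs to $\eta_2$ independently with probability $c(\beta'-\beta)$.

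Let $\hat\Cl$ be $\Cl(A)$ together with the loops of $\eta_1$ that meet it. By \eqref{eq:glue}, $\eta'$ joins $A'$ to $\hat\Cl$ with probability at least $c(\beta'-\beta)$ times the expectation in the statement. In that case take a chain of $\eta'$ from $A'$, stopped at its first loop that meets $\hat\Cl$. Only this last loop can have been resampled. So the chain lies in $\eta\cup\eta_2$ with probability at least $c(\beta'-\beta)$.
\end{proof}

Put $r_i=2^{qi}$ and $\xi_0=1$. For $i\ge1$ let $D_i=Kq\max(\xi_{i-1},r_i)$. Let $j_i$ be the least $j\ge1$ that satisfies \eqref{eq:gap} with $s=r_{i-1}$ and $D=D_i$, and set $\xi_i=Kq(j_i+1)D_i$. By Lemma~\ref{lem:SL}, $\xi_i$ is admissible for $r_i$. Note that $D_{i+1}\ge16D_i$. A probe meets at most two of the annuli in \eqref{eq:gap}, so
\begin{equation}\label{eq:ji}
(j_i-1)\,c_1/b_q\le2\,\E_\alpha^{r_i}\,m_{r_{i-1}}\big(\Cl(\gamma_0^{r_{i-1}})\big)\le K_q .
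\end{equation}
Call $i$ \emph{fast} if $j_i>2^{q/3}$. Define
\[
p_i=\sup_x\P_{\alpha+\delta}^{r_i}\big(W_0^{r_{i-1}}\lra W_x^{r_{i-1}}\big),
\]
where the two probes are independent also for $x=0$.

\begin{lemma}\label{lem:square}
If $q$ is large, there is $p_0>0$ such that $p_i>p_0$ for every fast $i$.
\end{lemma}

\begin{proof}
Put $s=r_{i-1}$. For $d=3$ no loops are needed. Let $X,X'$ be independent walks. The expected number of times $t,t',u,u'\le s^2$ with $X_t-X'_{t'}=X_u-X'_{u'}$ is at most $Cs^5$. By Cauchy--Schwarz the difference set of two probes has expected size at least $cs^3$. This says that $\E m_s(W_0^s)\ge c$. Only boundedly many cells contribute to this mass, so $p_i\ge c$.

Let $d\ge4$. Under $\P_\beta^{r_i}$ put $U_x=u_x^s(\Cl(W_0^s))$, and let
\[
\chi(\beta)=\E\sum_xU_x,\qquad a(z)=\E\sum_xU_xU_{x+z}.
\]
Let $\alpha\le\beta<\beta'\le\alpha+\delta$. Apply Lemma~\ref{lem:restart} to $W_0$ and $W_v$, sum over $v$, and use $1\wedge t\ge t-t^2$. This gives
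\begin{equation}\label{eq:square}
\chi(\beta')\ge c(\beta'-\beta)^2\Big(\chi(\beta)^2-\sum_za(z)^2\Big).
\end{equation}
By \eqref{eq:second}, $\sum_za(z)\le K_q$. By translation invariance $a(z)=\E Z$, where
\[
Z=\sum_x\P\big(W_x\text{ meets }\Cl(W_0')\text{ and }\Cl(W_z'')\ \big|\ \eta,W_0',W_z''\big)\le m_s(\Cl(W_0')).
\]
Raising the intensity to $\beta'$ adds loops that contain copies of each $W_x$, at rate $c(\beta'-\beta)$. Hence $c(\beta'-\beta)\,\E[1\wedge Z]\le p_i$. Since $\E Z^2\le K_q$, Cauchy--Schwarz gives $a(z)\le K_q\sqrt{p_i/(\beta'-\beta)}$.

Put $\beta_n=\alpha+\delta(1-2^{-n})$ and choose $n_0$ with $4^{n_0}>4^{dq}K_1$. Suppose that $p_i\le p_0$, with $p_0$ small depending on $q$. Then the sum in \eqref{eq:square} is at most one for the steps $n<n_0$, and
\[
\chi(\beta_{n+1})\ge c\delta^24^{-n}\big(\chi(\beta_n)^2-1\big).
\]
If $i$ is fast, then $\chi(\alpha)\ge c_1(2^{q/3}-1)/(2q)$ by \eqref{eq:ji}. For large $q$ this exceeds a large multiple of $\delta^{-2}$, and induction gives $\chi(\beta_n)\ge4^n\chi(\alpha)$. At $n=n_0$ this contradicts \eqref{eq:second}.
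\end{proof}

Fix $q\ge3$ such that Lemma~\ref{lem:square} holds and $(Kq)^2(2^{q/3}+1)\le2^{q/2}$.

\begin{lemma}\label{lem:spread}
If $i$ is fast, then at most $K_q$ indices $l<i$ are fast and satisfy $D_l\ge16r_i$.
\end{lemma}

\begin{proof}
Put $r=r_{i-1}$, and let $\Gamma=X[0,r^2]$ with $X_0=0$. By \eqref{eq:second} and Lemma~\ref{lem:walk}(b),
\begin{equation}\label{eq:total}
r^{-d}\sum_y\P_{\alpha+2\delta}^{r_i}(\Gamma\lra\gamma_y^r)\le K_q .
\end{equation}
By Lemma~\ref{lem:square} there is $z$ with $\E u_z^r(\Cl'(W_0^r))\ge p_0$, where $\Cl'$ refers to $\P_{\alpha+\delta}^{r_i}$. We show that, for each $l$ as in the statement, the terms with $D_l/2\le|y+rz|\le3D_l$ contribute at least $1/K_q$ to \eqref{eq:total}. These ranges are disjoint, so the lemma follows.

Let $A'$ be the part of $\Cl'(W_0^r)$ within distance $r$ of the cell $z$. Averaging $Ge_{A'}$ over that cell gives
\begin{equation}\label{eq:cap}
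\E\Cap(A')\ge cp_0r^{d-2}.
\end{equation}
Condition on $A'$, fix $l$, and put $s=r_{l-1}$. Let $\phi(y)=\E_y\sum_{t<T}e_{A'}(X_t)$, where $T$ is the duration of a probe of scale $s$. Because $Ge_{A'}\le1$,
\[
\phi(y)\le\P(\gamma_y^s\text{ meets }A'),\qquad\sum_{k\ge0}\E_y\phi(X_{ks^2})\le1 .
\]
Moreover $\sum_y\phi(y)=\E[T]\Cap(A')\ge cs^2\Cap(A')$. Let $\bar\phi(y)$ be the average of $\phi$ over the cell of scale $s$ that contains $y$. Then $\bar\phi\le1$ and
\begin{equation}\label{eq:potential}
\sum_{k\ge0}\E_y\bar\phi(X_{ks^2})\le2^d\qquad\text{for all }y .
\end{equation}

In the next three paragraphs clusters refer to an independent soup with law $\P_\alpha^{r_l}$. Call two probes $\gamma,g$ of scale $s$ a \emph{good pair} if $\gamma\lra g$, the distance between their starting points lies in $[D_l-s,2D_l+s]$, and both $\Cl(\gamma)$ and $\Cl(g)$ have mass at most $K_2$ on scale $s$. Since $l$ is fast, \eqref{eq:gap} fails for $j=1$. By \eqref{eq:second} and the symmetry between the two probes, we can choose $K_2\le K_q$ so that
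\[
s^{-d}\sum_y\P\big((\gamma_0^s,\gamma_y^s)\text{ is good}\big)\ge c_1/(2b_q).
\]

For $0\le k<(r/s)^2$ let $\gamma^{(k)}\subset\Gamma$ be the probe of scale $s$ that $X$ runs from time $ks^2$. For $v\in s\Z^d$ let $\mathcal P_v$ be a Poisson process of probes of scale $s$, started at $y$ with intensity $s^{-d}\bar\phi(y-v)$. Let $Z_v$ count the $(k,g)$ with $g\in\mathcal P_v$, $|X_{ks^2}|\le2r$ and $(\gamma^{(k)},g)$ good. Since $\sum_v\bar\phi(y-v)=s^{-d}\sum_{y'}\phi(y')$ for every $y$,
\begin{equation}\label{eq:first}
\sum_v\E Z_v\ge K_q^{-1}(r/s)^d\,r^{2-d}\Cap(A').
\end{equation}

We claim that $\E Z_v^2\le K_q\,\E Z_v$. By the Mecke equation it suffices to fix a counted $(k,g)$ and to bound the conditional mean number of $(k',g')$ with $k'\ge k$ and $\gamma^{(k')}\lra g'$. Condition on $X$ up to time $(k+1)s^2$, on $g$, and on $A=\Cl(\gamma^{(k)})\cup\Cl(g)$. Note that $m_s(A)\le2K_2$. A cluster joining $\gamma^{(k')}$ to $g'$ is contained in $A$ or disjoint from it. In the first case both probes meet $A$. Since $\sum_{n\ge1}p_{ns^2}\le Cs^{-d}$ and $\bar\phi\le1$, the mean number of such $(k',g')$ is at most
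\[
(2+Cm_s(A))(1+m_s(A))\le K_q .
\]
In the second case $k'>k$ and $g'\ne g$, and the loops avoiding $A$ are dominated by an independent soup. By \eqref{eq:potential} and \eqref{eq:second}, the mean number is then at most
\[
s^{-d}\sum_y\P_\alpha^{r_l}(\gamma_0^s\lra\gamma_y^s)\sum_{k'>k}\E\big[\bar\phi(X_{k's^2}+y-v)\mid X_{(k+1)s^2}\big]\le K_q .
\]
This proves the claim, and hence $\P(Z_v>0)\ge\E Z_v/K_q$.

If $Z_v>0$, then $\mathcal P_v$ meets $\Cl(\Gamma)$. Given $\Cl(\Gamma)$, this has probability at most
\[
1\wedge\sum_xu_x^s(\Cl(\Gamma))\,u_x^s(A'+v).
\]
The cluster $\Cl(\Gamma)$ only grows when $\P_\alpha^{r_l}$ is replaced by $\P_{\alpha+\delta}^{r_i}$. Also $Z_v=0$ unless $D_l-7r\le|v+rz|\le2D_l+7r$. Sum Lemma~\ref{lem:restart} over these $v$, and use \eqref{eq:first} and \eqref{eq:cap}. We obtain
\[
(s/r)^d\sum_v\P_{\alpha+2\delta}^{r_i}(\Gamma\lra W_0^r+v)\ge1/K_q .
\]
Each vertex is a possible starting point of $W_0^r+v$ for $(r/s)^d$ values of $v\in s\Z^d$. So this is the required contribution to \eqref{eq:total}.
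\end{proof}

\textbf{Proof of Theorem~\ref{thm:one}}. We first show that $\xi_i\le K_qr_i$ for all $i$. By \eqref{eq:ji} we always have $\xi_i\le K_q\max(\xi_{i-1},r_i)$. If $i$ is not fast, the factor $K_q$ can be replaced by $2^{q/2}$. Let $i\ge1$ be such that $\kappa=\xi_i/r_i$ is at least as large as all earlier ratios. Let $l\le i$ be the least index with $D_l\ge16r_i$. Then $\xi_{l-1}\le K_qr_i$. Applying Lemma~\ref{lem:spread} to the last fast index in $[l,i]$ shows that this interval contains at most $K_q$ fast indices. Hence $\kappa\le K_q2^{q(i-l)/2}$. On the other hand $16r_i\le D_l\le Kq\kappa r_l$, so $2^{q(i-l)}\le K_q\kappa$. Thus $\kappa\le K_q\sqrt\kappa$, and the ratios are bounded.

Next we pass from probes to crossings. Fix $i$ and $n\ge r_i$, and keep only the loops that meet $B_{2n}$. Say that a loop has \emph{level} $l$ if $r_{l-1}^2<\ell(\omega)\le r_l^2$. Among the clusters formed by the loops of level at most $l$, let $\Delta_l$ be the largest diameter. Let $a_l$ be the largest diameter of the union of the loops of level $l$ in one such cluster. Then $\Delta_0=0$ and $\Delta_l\le a_l+2\Delta_{l-1}$. Hence $\Delta_i\ge n$ forces $a_l\ge4^{l-i}n/2$ for some $l\le i$.

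Put $s=r_{l-1}$, $\lambda=1/\xi_l$ and $f(A)=\max_{y\in A}e^{\lambda|y|}$. The functions $f$ and
\[
F(A)=f(A)+\alpha\,\E_\alpha^{r_l}\sum_{\omega\text{ of level }l\text{ meets }\Cl(A)}\mu(\omega)f(\omega)
\]
are subadditive. By Lemma~\ref{lem:one} and the admissibility of $\xi_l$ we have $\E F(\gamma_y^s)\le K_qe^{\lambda|y|}$. By the same lemma, the sum of $\mu(\omega)F(\omega)$ over the loops of level $l$ that meet $B_s$ is at most $K_q$. By the Mecke equation, the $\P_\alpha^{r_l}$-probability that one of these loops shares a cluster with a loop of level $l$ that leaves $B_t$ is at most $K_qe^{-\lambda t}$. Cover $B_{2n}$ by translates of $B_s$ and use $\xi_l\le K_qr_l$. Since $q\ge3$,
\[
\P_\alpha^{r_i}(B_n\lra\partial B_{2n})\le K_q\sum_{l\le i}\Big(\frac n{r_l}\Big)^d\exp\Big(-\frac{2^{i-l}n}{K_qr_i}\Big),
\]
which tends to zero as $n/r_i\to\infty$, uniformly in $i$.

Now consider the loops of diameter at most $r$, and choose $i$ with $r_i\le\sqrt{nr}<r_{i+1}$. A walk stays within distance $r$ of its starting point for $t$ steps and is back there at time $t$ with probability at most $Ct^{-d/2}e^{-ct/r^2}$. So the loops that meet $B_{2n}$, have diameter at most $r$ and have more than $r_i^2$ steps have total weight at most $C(n/r_i)^de^{-cr_i^2/r^2}$. It follows that the probability that loops of diameter at most $r$ join $B_n$ to $\partial B_{2n}$ tends to zero as $n/r\to\infty$, uniformly in $r$.

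Fix a large ratio $n/r$. The translates of this crossing event by $n\Z^d$ have small probability, and their range of dependence is bounded in terms of $d$. A long connection produces a long path of such translates in $n\Z^d$. The usual count of paths gives \eqref{eq:main}.

For \eqref{eq:annulus}, let $n$ be large and take $r$ to be a small fixed fraction of $n$. Loops of diameter at most $r$ then cross the annulus with probability at most $1/2$. The larger loops that meet $B_{2n}$ have bounded total weight, by \eqref{eq:large} below. With probability bounded away from zero none of them is present, independently of the small loops. For bounded $n$ it suffices that no loop meets $B_{2n}$.

Thus $\alpha_1\ge\alpha_c$, and \eqref{eq:main} with a union bound gives $\alpha_*\ge\alpha_c$. Conversely, the one-arm probability tends to zero below $\alpha_1$ by \cite[Theorem 1.3]{CS16}, so $\alpha_1\le\alpha_c$. Above $\alpha_c$ the loops of some bounded length already percolate \cite[Theorem 1.1]{Cha17}, so $\alpha_*\le\alpha_c$, as noted in \cite{Gao26}. \qed

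\subsection{Proof of Theorem~\ref{thm:two}}

In this section constants may depend on $\alpha$. Put $\pi(n)=\P_\alpha(0\lra\partial B_n)$ and $\psi(n)=n^{2-d}\,\E_\alpha\Cap(\Kc_n)$. By \cite[Lemma 2.7]{CS16}, for $A\subset B_n$ the loops meeting $A$ and $\partial B_{2n}$ have total weight of order $n^{2-d}\Cap(A)$. Covering $B_n$ by smaller boxes gives, for $\rho>0$,
\begin{equation}\label{eq:large}
\mu(\omega\text{ meets }A,\ \diam\omega>\rho n)\le C_\rho n^{2-d}\Cap(A).
\end{equation}
The loops meeting $\partial B_{2n}$ are independent of $\Kc_n$, and $n^{2-d}\Cap(\Kc_n)\le C$. Hence $\pi(n)\ge c\psi(n)$.

The upper bound follows the recursion of \cite{Gao26}, see also \cite{Vog26}. Let $\rho\le1/10$ be small and $n$ large, and let $A$ be the cluster of the origin formed by the loops of diameter at most $\rho n$. If $A\subset B_{n/2}$, then $A\subset\Kc_n$, and a connection to $\partial B_n$ needs a larger loop that meets $A$. Otherwise the small loops join $0$ to $\partial B_{n/8}$ and $\partial B_{n/4}$ to $\partial B_{n/2}$. These two events are independent, and by Theorem~\ref{thm:one} the second has probability at most $8^{-d}$ if $\rho$ is small. So \eqref{eq:large} gives
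\[
\pi(n)\le C\psi(n)+8^{-d}\pi(n/8).
\]
Since $\psi(n/8)\le8^{d-2}\psi(n)$, the ratio $\pi/\psi$ is bounded. This proves the first formula. As $\pi$ decreases and $n^{d-2}\psi(n)$ increases, it also shows that $\pi(\rho n)\asymp\pi(n)$ for fixed $\rho$.

For the second formula let $|x|$ be large and $n=\rho|x|$, with $\rho$ small and fixed. By the two-set estimate in \cite[Section 3.2]{Vog25}, for $A\subset B_n$ and $A'\subset x+B_n$,
\[
\mu(\omega\text{ meets }A\text{ and }A')\asymp|x|^{4-2d}\Cap(A)\Cap(A').
\]
Let $\Kc'$ be the cluster of $x$ formed by the loops contained in $x+B_n$. The sets $\Kc_n$, $\Kc'$ and the loops meeting both boxes are independent. So a single loop joins $\Kc_n$ and $\Kc'$ with probability of order $\psi(n)^2$. If $0\lra x$ and there is no such loop, then $0\lra\partial B_n$ and $x\lra x+\partial B_n$ occur disjointly. By the BK inequality this has probability at most $\pi(n)^2$. Therefore $\P_\alpha(0\lra x)\asymp\pi(n)^2\asymp\pi(|x|)^2$. \qed

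\end{document}
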